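\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Ss}{{\mathbb S}}
\newcommand{\e}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
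\numberwithin{equation}{section}

\title[Singularities of the homogenized boundary data]{Singularities of boundary data in periodic homogenization and recovery of the microstructure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the effective Dirichlet data $g^*$ produced by periodic homogenization of a divergence type elliptic system with oscillating boundary values, and determine its regularity to all orders. The dependence of $g^*$ on the normal is given by a smooth function plus a rapidly convergent series over the rational directions, each term of which is smooth in polar coordinates around its direction. It follows that $g^*$ has Taylor expansions of every order outside a set of Hausdorff dimension zero, and that it belongs to $W^{s,p}$ for $s<1+(d-1)/p$, a range which cannot be enlarged. We then show that the singularities keep a record of the medium. For an open and dense set of symmetric scalar equations, the homogenized limits determine the whole periodic coefficient matrix up to a constant factor.
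\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^d$, $d\ge2$, be a bounded domain. For small $\e>0$ we are interested in the solution $u_\e:D\to\R^N$ of
\begin{equation}\label{problem}
-\nabla\cdot\Big(A\Big(\frac x\e\Big)\nabla u_\e\Big)=0\ \text{ in } D,\qquad u_\e(x)=g\Big(x,\frac x\e\Big)\ \text{ on }\partial D .
\end{equation}
The tensor $A=(A^{\alpha\beta})_{1\le\alpha,\beta\le d}$ consists of real $N\times N$ matrices, and $\nabla\cdot A\nabla u=\partial_\alpha(A^{\alpha\beta}\partial_\beta u)$. The indices $\alpha,\beta$ are summed whenever they are repeated.

\smallskip
\noindent\textbf{Assumptions.} The following four conditions hold throughout the paper.
\begin{itemize}
\item[(A1)] (Periodicity) $A(y)$ and $g(x,y)$ are $\Z^d$-periodic in $y$.
\item[(A2)] (Ellipticity) For some $\lambda>0$ we have $A(y)F\cdot F\ge\lambda|F|^2$ for all $y\in\R^d$ and $F\in\R^{N\times d}$.
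\item[(A3)] (Smoothness) $A$, $g$ and $\partial D$ are of class $C^\infty$.
\item[(A4)] (Convexity) The principal curvatures of $\partial D$ are positive.
\end{itemize}
A fifth condition appears only in one corollary.
\begin{itemize}
\item[(A5)] (Layers) $(\nu_0\cdot\nabla)A=0$ for some $\nu_0\in\Z^d\setminus\{0\}$.
\end{itemize}

Let $A^0$ be the homogenized tensor and $n(x)$ the inward unit normal to $\partial D$. The limit of $u_\e$ was identified by D. G\'erard-Varet and N. Masmoudi.

\begin{theorem}\label{thm-GM}{\normalfont(see \cite[Theorem 1.1]{GM})}
There is $g^*\in L^\infty(\partial D)$ such that $u_\e$ converges in $L^2(D)$ to the solution $u_0$ of
$$
-\nabla\cdot A^0\nabla u_0=0\ \text{ in }D,\qquad u_0=g^*\ \text{ on }\partial D .
$$
\end{theorem}

The new data is a weighted average of the old one (see \cite{Pr,AKMP}),
\begin{equation}\label{g-star}
g^*(x)=\int_{\T^d}\omega(n(x),\theta)\,g(x,\theta)\,d\theta ,
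\end{equation}
where the $N\times N$ matrix $\omega$ depends only on $A$. Thus the regularity of $g^*$ is a question about the dependence of $\omega$ on the direction $n$. This question involves small divisors. For $0<\kappa\le1$ and $l>0$ put
$$
\mathcal A_{\kappa,l}=\{n\in\Ss^{d-1}:\ |\xi-(\xi\cdot n)n|\ge\kappa|\xi|^{-l}\text{ for all }\xi\in\Z^d\setminus\{0\}\},
$$
and let $\Gamma_{\kappa,l}=\{x\in\partial D: n(x)\in\mathcal A_{\kappa,l}\}$. We call $n$ \emph{Diophantine} if it lies in some $\mathcal A_{\kappa,l}$.

The analysis of \cite{GM} bounds the Lipschitz constant of $g^*$ on $\Gamma_{\kappa,l}$ by $C\kappa^{-2}$. Regularity on open parts of the boundary was first studied by H. Aleksanyan \cite{Al}, who proved under (A5) that $g^*$ is locally Lipschitz on $\{n(x)\cdot\nu_0\ne0\}$. For general $A$ the integrability of $\nabla g^*$ was improved in \cite{AKMP} and \cite{SZ1}. W. Feldman and Y. P. Zhang \cite{FZ} proved H\"older continuity. The strongest published result that we know of is due to Z. Shen and J. Zhuge \cite{SZ2}, and says that $g^*\in W^{1,p}(\partial D)$ for all $p<\infty$. None of these results goes past the first derivative. The exception is the case where the correctors of the adjoint operator vanish, in which $g^*$ is smooth \cite{ASS,Al}.

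Our first result describes $\omega$ to all orders. Let $\Lambda\neq\{0\}$ be a subgroup of $2\pi\Z^d$ containing all the Fourier frequencies of $A$. One can always take $\Lambda=2\pi\Z^d$. Set
$$
\Lambda^\times=\Lambda\setminus\{0\},\qquad \cR=\{\xi/|\xi|:\ \xi\in\Lambda^\times\}.
$$
The \emph{height} $h(\nu)$ of $\nu\in\cR$ is the length of the shortest vector of $\Lambda^\times$ with direction $\nu$. Polar coordinates $r=r_\nu(n)$, $w=w_\nu(n)$ around $\nu$ are defined by
$$
n=\nu\cos r+w\sin r,\qquad 0\le r\le\pi,\quad w\in\Ss_\nu:=\Ss^{d-1}\cap\nu^\perp .
$$

\begin{theorem}\label{thm-structure}{\normalfont(The Structure Theorem)}
There are functions $\omega_0\in C^\infty(\Ss^{d-1}\times\T^d)$ and $\Phi_\nu\in C^\infty([0,\pi]\times\Ss_\nu\times\T^d)$, $\nu\in\cR$, with $\Phi_\nu=0$ for $r\ge1$, such that
\begin{equation}\label{structure}
\omega(n,\theta)=\omega_0(n,\theta)+\sum_{\nu\in\cR}r_\nu(n)\,\Phi_\nu\big(r_\nu(n),w_\nu(n),\theta\big),
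\end{equation}
and for all $j,m\ge0$
\begin{equation}\label{structure-bound}
\|\Phi_\nu\|_{C^j}\le C_{j,m}\,h(\nu)^{-m}.
\end{equation}
\end{theorem}

The right-hand side of \eqref{structure} is Lipschitz in $n$, and we use the corresponding continuous representative of $g^*$. The point of the theorem is what it says about higher derivatives.

\begin{cor}\label{cor-main}
The homogenized data has the following properties.
\begin{itemize}
\item[(a)] If $\Gamma_{\kappa,l}\neq\emptyset$, there is $G\in C^\infty(\partial D)$ such that for all $j\ge1$
$$
\|G\|_{C^j}\le C_j\kappa^{1-j},\qquad |g^*(x)-G(x)|\le C_j\kappa^{1-j}\dist(x,\Gamma_{\kappa,l})^j ,
$$
with $C_j$ independent of $\kappa$ and $x$.
\item[(b)] $g^*$ has a Taylor expansion of every order at each point with a Diophantine normal. The remaining points form a set of Hausdorff dimension zero.
\item[(c)] $g^*\in W^{s,p}(\partial D)$ whenever $1\le p<\infty$ and $0\le s<1+\frac{d-1}p$.
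\item[(d)] Under {\normalfont(A5)}, $g^*$ is $C^\infty$ on $\{n(x)\cdot\nu_0\ne0\}$, and there $|\nabla^jg^*(x)|\le C_j|n(x)\cdot\nu_0|^{1-j}$ for all $j\ge1$.
\end{itemize}
\end{cor}

The range in (c) is optimal, already for the simplest layered medium.

\begin{example}\label{ex-laminate}
Let $N=1$ and $A=a(y_1)I$ with $a$ non-constant. By Theorem \ref{thm-structure}, $g^*$ is smooth except at the two points with normal $\pm(1,0,\dots,0)$. There is a trigonometric polynomial $g=g(y)$ for which $g^*\notin W^{1+(d-1)/p,\,p}(\partial D)$ for every $1\le p<\infty$.
\end{example}

The last assertion is verified in subsection \ref{sec-bloch}.

Our second result concerns the information carried by the singularities. For boundary values which do not oscillate, the limit $u_0$ depends on the medium only through the constant tensor $A^0$. With oscillating boundary values, it turns out that typically nothing is lost in the limit. Let $N=1$, and let $\cS$ be the set of smooth, periodic, symmetric and positive definite matrix fields, with the $C^\infty$ topology. Denote by $u_0^{A}[g]$ the limit in Theorem \ref{thm-GM}.

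\begin{theorem}\label{thm-inverse}{\normalfont(The Uniqueness Theorem)}
There is an open and dense set $\cG\subset\cS$, containing all constant positive definite matrices, with the following property. Let $A\in\cG$ and $B\in\cS$, and suppose that in one domain $D$ we have $u_0^A[g]=u_0^B[g]$ for all $g$. Then $B=cA$ for some constant $c>0$.
\end{theorem}

The competitor $B$ is arbitrary: it need not be close to $A$, nor belong to $\cG$. The factor $c$ clearly cannot be determined. There is no other ambiguity, although $A$ is anisotropic. Inverse problems of this kind have been studied for Hamilton--Jacobi equations \cite{LTY}, where the datum is the effective Hamiltonian. We know of no earlier result for \eqref{problem}.

\smallskip
\noindent\textbf{Notation.} For $\xi\in2\pi\Z^d$ we write $e_\xi(\theta)=e^{i\xi\cdot\theta}$ and $c_\xi(f)=\int_{\T^d}fe_{-\xi}$. We identify a periodic function with the sequence of its Fourier coefficients. Given $n\in\Ss^{d-1}$, we put $\xi'=\xi-(\xi\cdot n)n$. A direction is \emph{irrational} if it is not parallel to an integer vector. Distances on the sphere are geodesic. We write $\la\xi\ra=(1+|\xi|^2)^{1/2}$, and $\la f,f'\ra$ for the Hermitian product in $\ell^2$. The dot product is bilinear, also for complex vectors. We fix an even function $\phi\in C_c^\infty((-1,1))$ with $0\le\phi\le1$ and $\phi=1$ on $[-\frac12,\frac12]$. An estimate with a constant $C_m$ is asserted for every $m$, and $O(H^{-\infty})$ means $O(H^{-m})$ for every $m$.

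\section{Boundary layer systems and the weight $\omega$}

Let $L=-\nabla\cdot A(y)\nabla$ and $\Omega_{n,a}=\{y\cdot n>a\}$. The homogenized data is built from the solutions of
\begin{equation}\label{bl}
Lv=0\ \text{ in }\Omega_{n,a},\qquad v=\varphi\ \text{ on }\partial\Omega_{n,a}.
\end{equation}
The next statement collects what we need from earlier work.

\begin{theorem}\label{thm-known}
Let $\varphi\in C^\infty(\T^d;\R^N)$.
\begin{itemize}
\item[1.] {\normalfont(see \cite{GM} and \cite[Theorem 2.1 and Remark 2.2]{SZ2})} Problem \eqref{bl} has a unique bounded solution, and $\|v\|_\infty\le C\|\varphi\|_\infty$ with $C$ independent of $n$ and $a$.
\item[2.] {\normalfont(see \cite[Theorem 1.2]{Pr})} If $n$ is irrational, then as $y\cdot n\to\infty$ the solution tends to a constant $\mu(n,\varphi)$, which does not depend on $a$.
\item[3.] {\normalfont(see \cite[Theorem 1.2]{FZ} and \cite{SZ2})} The function $\mu(\cdot,\varphi)$ extends continuously to $\Ss^{d-1}$.
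\item[4.] {\normalfont(see \cite{GM})} $g^*(x)=\mu(n(x),g(x,\cdot))$ for almost every $x\in\partial D$.
\end{itemize}
\end{theorem}

The constant $\mu(n,\varphi)$ is the \emph{boundary layer tail}. We extend it to complex data by linearity, and to matrix data column by column. It equals $\varphi$ when $\varphi$ is constant, and
\begin{equation}\label{tail-bound}
|\mu(n,\varphi)|\le C\|\varphi\|_\infty .
\end{equation}
Suppose $\xi\in2\pi\Z^d\setminus\Lambda$. Then there is $z\in\R^d$ with $e_\xi(z)\ne1$ and $e_\eta(z)=1$ for all $\eta\in\Lambda$. Translation by $z$ preserves $A$, so it preserves tails, and it multiplies $e_\xi$ by $e_\xi(z)$. Hence $\mu(n,e_\xi I)=0$. The weight in \eqref{g-star} is therefore
\begin{equation}\label{omega}
\omega(n,\theta)=I+\sum_{\xi\in\Lambda^\times}\mu(n,e_\xi I)\,e_{-\xi}(\theta).
\end{equation}
Rapid convergence of this series will be shown in Lemma \ref{lem-approx}.

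\smallskip
\noindent\textbf{The strategy of the proof.}
We never compare solutions of \eqref{bl} for two different normals. We construct approximations $\omega^H$, depending on a large parameter $H$, with two properties. The first is that $\omega-\omega^H=O(H^{-\infty})$ on average over $n$. The second is that every derivative of $\omega^H$, taken in polar coordinates near the rational directions, is bounded by some power of $H$. Interpolation then yields Theorem \ref{thm-structure}. This last step is familiar from inverse theorems of approximation theory and from KAM theory, where statements like Corollary \ref{cor-main}(a) are also classical (cf. \cite{Po}).

To define $\omega^H$, in Section \ref{sec-layer} we solve \eqref{bl} approximately by a single layer potential whose density is a trigonometric polynomial of degree $H$. In Fourier variables the single layer operator is the integral of the Bloch resolvent of $L$ along the line $\R n$. This line passes a lattice point $\xi$ at distance $|\xi'|$, which is the small divisor of the problem. The operator is coercive with respect to the weight $|\xi'|^{-1}$, so its inverse contains no small divisors. In Section \ref{sec-reg} we study the line integral as $\xi'\to0$, and obtain the second property. A different reduction of $\omega$ to the period cell, through a Riccati equation that is then truncated numerically, was found by S. Moskow \cite{Mo}.

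Section \ref{sec-inverse} starts from the observation that a decaying Bloch solution has zero tail. Near a rational direction there are Bloch solutions which decay slowly, and they are close to the correctors. This expresses a weighted Radon transform of the correctors through the singularities of $\omega$. That a slow scale governs the tail near a rational direction was observed in \cite{CK,FK,FZ}.

\section{Single layer potentials with polynomial densities}\label{sec-layer}

\subsection{The Bloch resolvent}
For $k\in\C^d$ let $L(k)=-(\nabla+ik)\cdot A(\nabla+ik)$, so that $L(e^{ik\cdot y}f)=e^{ik\cdot y}L(k)f$. On periodic functions with frequencies in $\Lambda$, this operator acts through the matrix with $N\times N$ blocks
$$
L(k)_{\xi\eta}=(k+\xi)_\alpha\,c_{\xi-\eta}(A^{\alpha\beta})\,(k+\eta)_\beta,\qquad \xi,\eta\in\Lambda .
$$

\begin{lem}\label{lem-resolvent}
For $k\in\R^d\setminus\Lambda$ the matrix $L(k)$ has an inverse $R(k)$ with the following properties.
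\begin{itemize}
\item[(a)] $|R(k)_{\xi\eta}|\le C_m|k+\xi|^{-1}|k+\eta|^{-1}\la\xi-\eta\ra^{-m}$.
\item[(b)] For finitely supported $f$,
$$
c\sum_\xi\frac{|f_\xi|^2}{|k+\xi|^2}\le\Re\la R(k)f,f\ra\le|\la R(k)f,f\ra|\le C\sum_\xi\frac{|f_\xi|^2}{|k+\xi|^2}.
$$
\item[(c)] On $\{\dist(k,\Lambda)\ge1\}$, each derivative of $R(k)_{\xi\eta}$ is bounded uniformly in $\xi,\eta$.
\item[(d)] If $\zeta\in\Lambda$ and $k+\zeta=s\vartheta$, where $\vartheta\in\Ss^{d-1}$ and $s\in[-2,2]\setminus\{0\}$, then
$$
R(k)_{\xi\eta}=s^{-q}\,Q^\zeta_{\xi\eta}(s,\vartheta),\qquad q=\delta_{\xi\zeta}+\delta_{\eta\zeta}.
$$
Here $Q^\zeta_{\xi\eta}$ is smooth on $[-2,2]\times\Ss^{d-1}$, and $\|Q^\zeta_{\xi\eta}\|_{C^j}\le C_{j,m}\la\xi-\eta\ra^{-m}$.
\end{itemize}
\end{lem}

\begin{proof}
Given real unit vectors $u_\xi$, $\xi\in\Lambda$, let $\cM_{\xi\eta}=(u_\xi)_\alpha c_{\xi-\eta}(A^{\alpha\beta})(u_\eta)_\beta$. For $f\in\ell^2(\Lambda;\C^N)$ the field $F=\sum_\eta f_\eta\otimes u_\eta\,e_\eta$ satisfies
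$$
\|F\|_{L^2}=\|f\|,\qquad \la\cM f,f\ra=\int_{\T^d}AF\cdot\overline F .
$$
Hence $\cM$ is bounded and $\Re\la\cM f,f\ra\ge\lambda\|f\|^2$. It follows that $\cM^{-1}$ is bounded and coercive as well. Since $A$ is smooth, $|\cM_{\xi\eta}|\le C_m\la\xi-\eta\ra^{-m}$. By Lemma \ref{lem-jaffard} the same holds for $\cM^{-1}$, uniformly in the vectors $u_\xi$.

Write $k+\xi=s_\xi u_\xi$ with real $s_\xi\neq0$. Then $L(k)_{\xi\eta}=s_\xi\cM_{\xi\eta}s_\eta$, and so
$$
R(k)_{\xi\eta}=s_\xi^{-1}(\cM^{-1})_{\xi\eta}\,s_\eta^{-1}.
$$
The choice $s_\xi=|k+\xi|$ gives (a) and (b). In the region of (c), the derivatives of $u_\xi$ and $s_\xi^{-1}$ are bounded uniformly in $\xi$. A derivative of $\cM^{-1}$ is a sum of products of $\cM^{-1}$ and derivatives of $\cM$, and rapid decay off the diagonal is preserved under products. This proves (c). For (d) we take $s_\zeta=s$ and $u_\zeta=\vartheta$, keep $s_\xi=|k+\xi|\ge2\pi-2$ for $\xi\ne\zeta$, and argue in the same way in the variables $(s,\vartheta)$.
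\end{proof}

It will be essential that (d) holds with one smooth function $Q^\zeta_{\xi\eta}$ for both signs of $s$.

\subsection{A finite system for the tail}
Fix $\rho\in C_c^\infty((-1,0))$ with $\int\rho=1$, and let $\widehat\rho(\tau)=\int\rho(t)e^{-i\tau t}dt$. Let $K$ be a large constant, to be chosen in Lemma \ref{lem-galerkin}. For $H\ge K$ put
$$
T=KH,\qquad \gamma(\tau)=\widehat\rho(\tau/T)\,\phi(\tau/H^2),\qquad \Lambda_H=\{\xi\in\Lambda:\ 0<|\xi|\le H\}.
$$
The derivatives of $\gamma$ are bounded uniformly in $H$, and
\begin{equation}\label{gamma}
|\gamma(\tau)-1|\le C_0\min\{1,|\tau|/T\},\qquad |\gamma(\tau)-\widehat\rho(\tau/T)|\le C_mH^{-m},
\end{equation}
where $C_0$ does not depend on $K$. For $n\notin\cR$ and $\xi,\eta\in\Lambda^\times$ define
\begin{align}
S_{\xi\eta}(n)&=\frac1{2\pi}\int_\R\gamma(\tau)R(\tau n)_{\xi\eta}\,d\tau,\label{def-S}\\
b_\eta(n)&=\frac1{2\pi}\pv\int_\R\gamma(\tau)R(\tau n)_{0\eta}\,d\tau-\frac i2\,Q^0_{0\eta}(0,n).\label{def-b}
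\end{align}
By Lemma \ref{lem-resolvent}(d), the first integrand is smooth at $\tau=0$ and the second has at most a simple pole there. Let $S=S(n)$ denote the finite matrix $(S_{\xi\eta})_{\xi,\eta\in\Lambda_H}$. Our approximations are
\begin{equation}\label{def-omegaH}
\mu^H_\xi=-\sum_{\eta\in\Lambda_H}b_\eta\,(S^{-1})_{\eta\xi},\qquad
\omega^H(n,\theta)=I+\sum_{\xi\in\Lambda_H}\mu^H_\xi(n)\,e_{-\xi}(\theta).
\end{equation}

\begin{lem}\label{lem-galerkin}
If $K$ is large enough in terms of $\lambda$ and $\sup|A|$, then $S$ is invertible, and uniformly in $H\ge K$, $n\notin\cR$ and $\xi,\eta\in\Lambda_H$ we have
\begin{gather}
|(S^{-1})_{\eta\xi}|\le C_m|\eta'|^{1/2}|\xi'|^{1/2}\la\xi-\eta\ra^{-m},\qquad |(S_{\xi\xi})^{-1}|\le C|\xi'|,\label{S-inv}\\
|\mu_\xi^H|\le C_m\la\xi\ra^{-m}.\label{muH}
\end{gather}
\end{lem}

\begin{proof}
We have $\int_\R|\tau n+\xi|^{-2}d\tau=\pi/|\xi'|$. Lemma \ref{lem-resolvent}(a) and the Cauchy--Schwarz inequality give, for all $\xi,\eta\in\Lambda^\times$,
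\begin{equation}\label{R-int}
\begin{aligned}
\int_\R|R(\tau n)_{\xi\eta}|\,d\tau&\le C_m|\xi'|^{-1/2}|\eta'|^{-1/2}\la\xi-\eta\ra^{-m},\\
\int_{|\tau|\ge1}|R(\tau n)_{0\eta}|\,d\tau&\le C_m|\eta'|^{-1/2}\la\eta\ra^{-m}.
\end{aligned}
\end{equation}
Let $f$ be supported in $\Lambda_H$. For $|\tau|\le\sqrt KH$ we have $|\gamma-1|\le C_0/\sqrt K$. So for large $K$, Lemma \ref{lem-resolvent}(b) shows that on this interval
$$
\Re\big(\gamma(\tau)\la R(\tau n)f,f\ra\big)\ge\frac c2\sum_\xi\frac{|f_\xi|^2}{|\tau n+\xi|^2}.
$$
For other $\tau$ the same inequality holds with $-C$ in place of $c/2$. If $|\xi|\le H$, then
$$
\int_{|\tau|>\sqrt KH}\frac{d\tau}{|\tau n+\xi|^2}\le\frac2{(\sqrt K-1)H}\le\frac2{(\sqrt K-1)|\xi'|}.
$$
Increasing $K$, we conclude that $\Re\la Sf,f\ra\ge c'\sum_\xi|f_\xi|^2/|\xi'|$. This gives the bound on $(S_{\xi\xi})^{-1}$. Together with \eqref{R-int}, it shows that the matrix $(|\xi'|^{1/2}S_{\xi\eta}|\eta'|^{1/2})$ satisfies the hypotheses of Lemma \ref{lem-jaffard} uniformly in $H$ and $n$. Thus \eqref{S-inv} holds.

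Next, $|b_\eta|\le C_m|\eta'|^{-1/2}\la\eta\ra^{-m}$. Indeed, \eqref{R-int} controls the part $|\tau|\ge1$ of \eqref{def-b}, and the rest is bounded by $C\|Q^0_{0\eta}\|_{C^1}$. Combining this with \eqref{S-inv} we get \eqref{muH}.
\end{proof}

To measure the error we use the function
$$
\Theta(n)=\sum_{\zeta\in2\pi\Z^d\setminus\{0\}}|\zeta'|^{-1/2}|\zeta|^{-d-1}.
$$
It is bounded below by a positive constant, and it is integrable on $\Ss^{d-1}$ because $\int|\zeta'|^{-1/2}d\sigma(n)\le C$. If $\Theta(n)<\infty$, then $n$ is irrational and $|\zeta'|\ge c(n)|\zeta|^{-2d-2}$ for all lattice points $\zeta\neq0$.

\begin{lem}\label{lem-approx}
For all $n\in\Ss^{d-1}$ we have $|\mu(n,e_\xi I)|\le C_m\la\xi\ra^{-m}$. In particular $\omega$ is continuous, and smooth in $\theta$ uniformly in $n$. Moreover,
\begin{equation}\label{approx}
\sup_\theta|\omega(n,\theta)-\omega^H(n,\theta)|\le C_mH^{-m}\Theta(n).
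\end{equation}
\end{lem}

\begin{proof}
Let $\Theta(n)<\infty$ and $\xi\in\Lambda_{H/2}$. Put $f_\eta=(S^{-1})_{\eta\xi}$ and $f=\sum_{\eta\in\Lambda_H}f_\eta e_\eta$. Consider
$$
V(\theta,t)=\frac1{2\pi}\pv\int_\R e^{i\tau t}\,\widehat\rho(\tau/T)\,\big(R(\tau n)f\big)(\theta)\,d\tau,\qquad v(y)=V(y,y\cdot n).
$$
Let $\ell=\sum_\eta Q^0_{0\eta}(0,n)f_\eta$. By Lemma \ref{lem-resolvent}(a),(d) and the lower bound $|\tau n+\zeta|\ge|\zeta'|\ge c(n)|\zeta|^{-2d-2}$, the function $R(\tau n)f-\ell\phi(\tau)/\tau$ is bounded in every $C^j(\T^d)$, uniformly in $\tau$. Hence $V$ is smooth and bounded. By the Riemann--Lebesgue lemma, $V(\theta,t)\to\frac i2\ell$ uniformly in $\theta$ as $t\to+\infty$. Also
$$
Lv(y)=\frac1{2\pi}\int_\R e^{i\tau n\cdot y}\,\widehat\rho(\tau/T)\,d\tau\;f(y)=T\rho(Tn\cdot y)f(y),
$$
which vanishes in $\Omega_{n,0}$. Thus $v$ is the bounded solution of \eqref{bl} with $a=0$ and data $\varphi=V(\cdot,0)$, and
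\begin{equation}\label{tail-V}
\mu(n,\varphi)=\tfrac i2\ell .
\end{equation}

We now compute $\varphi$, whose frequencies lie in $\Lambda$. By \eqref{R-int} and \eqref{S-inv}, for $\zeta\in\Lambda^\times$
\begin{equation}\label{Rf}
\int_\R|(R(\tau n)f)_\zeta|\,d\tau\le C_m|\zeta'|^{-1/2}H^{1/2}\la\zeta-\xi\ra^{-m}.
\end{equation}
If $|\zeta|>H$, then $|\zeta-\xi|\ge|\zeta|/2$, so \eqref{Rf} gives
$$
|c_\zeta(\varphi)|\le C_mH^{-m}|\zeta'|^{-1/2}|\zeta|^{-d-1}.
$$
If $\zeta\in\Lambda_H$, we replace $\widehat\rho(\tau/T)$ by $\gamma(\tau)$. By \eqref{gamma} and \eqref{Rf} the error obeys the same bound. What remains is $\sum_\eta S_{\zeta\eta}f_\eta=\delta_{\zeta\xi}I$. Summing over $\zeta$ we obtain
\begin{equation}\label{phi-approx}
\|\varphi-c_0(\varphi)-e_\xi I\|_\infty\le C_mH^{-m}\Theta(n).
\end{equation}
For the zero mode the same replacement, which affects only $|\tau|\ge1$, gives
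$$
c_0(\varphi)-\tfrac i2\ell=\sum_\eta b_\eta f_\eta+O(H^{-\infty})=-\mu^H_\xi+O(H^{-\infty}).
$$
Now apply $\mu(n,\cdot)$ to the function in \eqref{phi-approx}. Using \eqref{tail-bound} and \eqref{tail-V}, we find
$$
|\mu(n,e_\xi I)-\mu^H_\xi(n)|\le C_mH^{-m}\Theta(n),\qquad \xi\in\Lambda_{H/2}.
$$
Letting $H\to\infty$ in \eqref{muH} proves the first assertion for almost every $n$. It extends to all $n$ by part 3 of Theorem \ref{thm-known}. Finally, the modes $|\xi|>H/2$ contribute $O(H^{-\infty})$ to both $\omega$ and $\omega^H$, and \eqref{approx} follows.
\end{proof}

\section{The regularity of $g^*$}\label{sec-reg}

\subsection{Derivatives of the approximations}
Put
$$
\cR_H=\{\nu\in\cR:\ h(\nu)\le H^3\},\qquad \delta=H^{-6},
$$
and take $H$ so large that $\cR_H\ne\emptyset$. Non-parallel vectors of $2\pi\Z^d$ satisfy $|\xi\wedge\eta|\ge4\pi^2$. Hence distinct points of $\cR_H$ are at distance at least $10\delta$ from each other.

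We call a family $F=F_H$ of smooth matrix functions on $\Ss^{d-1}\setminus\cR_H$ \emph{tame} if for each $j$ there are $C_j$ and $m_j$, independent of $H$ and of any auxiliary indices, such that
\begin{itemize}
\item[(T1)] $|\nabla^jF(n)|\le C_j\big(H/\dist(n,\cR_H)\big)^{m_j}$;
\item[(T2)] for each $\nu\in\cR_H$, the function $F(\nu\cos r+w\sin r)$ extends smoothly to $[0,2\delta]\times\Ss_\nu$, with $C^j$ norm at most $C_jH^{m_j}$.
\end{itemize}
A tame family is bounded by a power of $H$. The size of our matrices will be polynomial in $H$, so products of tame families are tame, as are sums of polynomially many terms. The inverse of a tame family is tame provided that it is bounded by a power of $H$. This follows by differentiating the inverse, since the bound extends to $r=0$ by continuity. Finally, if $F_H$ is tame then so is $F_{H/2}$. Indeed, at the points of $\cR_H\setminus\cR_{H/2}$, condition (T2) follows from (T1) and the separation above.

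For indices in $\Lambda_H$, the formulas \eqref{def-S} and \eqref{def-b} make sense for all $n\notin\cR_H$, because $\gamma$ is supported in $|\tau|\le H^2$. The bounds of Lemma \ref{lem-galerkin} remain valid there by continuity.

\begin{lem}\label{lem-entries}
For $\xi,\eta\in\Lambda_H$, the functions $|\xi'|$, $|\xi'|S_{\xi\xi}$, $b_\eta$, and $S_{\xi\eta}$ with $\xi\ne\eta$, are tame.
\end{lem}

\begin{proof}
The claim for $|\xi'|$ is clear, as $|\xi'|=|\xi|\sin r$ in polar coordinates around $\pm\xi/|\xi|$. For the other functions, split $R(k)$ using the cut-offs $\phi(|k+\zeta|/2)$, $\zeta\in\Lambda$, whose supports are disjoint. By Lemma \ref{lem-resolvent}(c), the part away from $\Lambda$ contributes a smooth function of $n$ with polynomially bounded derivatives. So does the part with $\zeta=0$, by Lemma \ref{lem-resolvent}(d) with $(s,\vartheta)=(\tau,n)$, and so does the last term of \eqref{def-b}.

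There remain $O(H^{2d})$ terms with $0<|\zeta|\le H^2+2$. We allow $\xi=0$ in order to cover $b_\eta$. After the substitution $\sigma=\tau+\zeta\cdot n$, these terms are multiples of
$$
I_\zeta(n)=\int_\R\gamma(\sigma-\zeta\cdot n)\,\phi(s/2)\,s^{-q}Q^\zeta_{\xi\eta}(s,\vartheta)\,d\sigma,\qquad s\vartheta=\zeta'+\sigma n ,
$$
where $q=\delta_{\xi\zeta}+\delta_{\eta\zeta}$. Since $|s|\ge|\zeta'|$, differentiation under the integral gives $|\nabla^jI_\zeta|\le C_j(H^3/|\zeta'|)^{m_j}$. As $|\zeta'|\ge\dist(n,\{\pm\zeta/|\zeta|\})$, this proves (T1). It also proves (T2) at every $\nu\neq\pm\zeta/|\zeta|$.

Now let $\zeta=\pm|\zeta|\nu$ and $n=\nu\cos r+w\sin r$ with $r\le2\delta$. Then
$$
\zeta'=xu,\qquad x=|\zeta|\sin r\le1,\qquad u=\pm(\nu\sin r-w\cos r).
$$
The vectors $u,n$ are orthonormal and depend smoothly on $(r,w)$. So $I_\zeta$ is the integral, over the line $\{(x,\sigma):\sigma\in\R\}$ in the plane with basis $u,n$, of a function of the type considered in Lemma \ref{lem-line}. The role of $\Phi$ in that lemma is played by
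$$
\Phi(s,\vartheta_1,\vartheta_2)=\gamma(s\vartheta_2-\zeta\cdot n)\,\phi(s/2)\,Q^\zeta_{\xi\eta}(s,\vartheta_1u+\vartheta_2n),
$$
with parameters $(r,w)$, and its derivatives are bounded by powers of $H$. We apply the lemma with $x$ as an independent variable, and then put $x=|\zeta|\sin r$. This gives (T2) for $I_\zeta$ if $q\le1$, and for $|\zeta'|I_\zeta$ if $q=2$. The case $q=2$ occurs only for $\xi=\eta=\zeta$, which finishes the proof.
\end{proof}

\begin{lem}\label{lem-tame}
The coefficients $\mu^H_\xi$, $\xi\in\Lambda_H$, are tame.
\end{lem}

\begin{proof}
Let $S'$ be $S$ with its diagonal blocks removed, and let $Y$ be the block diagonal matrix with blocks $(S_{\xi\xi})^{-1}=|\xi'|\,(|\xi'|S_{\xi\xi})^{-1}$. By Lemma \ref{lem-entries} and \eqref{S-inv}, both $S'$ and $Y$ are tame. Hence so is $YS=I+YS'$. Its inverse is
$$
S^{-1}(S-S')=I-S^{-1}S',
$$
which is bounded by a power of $H$ because of \eqref{S-inv}. Therefore $(YS)^{-1}$ is tame, and so is $S^{-1}=(YS)^{-1}Y$. The claim now follows from \eqref{def-omegaH}.
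\end{proof}

\subsection{Summation}

\begin{proof}[Proof of Theorem \ref{thm-structure}]
Fix a large $H_0$, and let $H$ run through the numbers $2^iH_0$, $i\ge0$. Put $F_{H_0}=\omega^{H_0}$, and $F_H=\omega^H-\omega^{H/2}$ for $H>H_0$. By Lemma \ref{lem-tame}, $F_H$ and its derivatives in $\theta$ are tame, uniformly in $\theta$. By \eqref{approx}, $\omega=\sum_HF_H$ for almost every $n$, and
$$
\|F_H\|_{L^1(\Ss^{d-1}\times\T^d)}=O(H^{-\infty}).
$$
Decompose
$$
F_{H,\nu}=\phi(r_\nu/\delta)F_H\quad(\nu\in\cR_H),\qquad F_{H,0}=F_H-\sum_{\nu\in\cR_H}F_{H,\nu}.
$$
We regard $F_{H,0}$ as a function on $\Ss^{d-1}\times\T^d$, and $F_{H,\nu}$ as a function on $[0,1]\times\Ss_\nu\times\T^d$. Up to isometry these two compact manifolds do not depend on $H$ or $\nu$.

Let $F$ be any one of these functions. It is smooth, and $\|F\|_{C^j}\le C_jH^{m_j'}$ for all $j$. Its $L^1$ norm is $O(H^{-\infty})$, where on the second manifold we use the measure $r^{d-2}dr\,dw\,d\theta$. If $X=\sup|F|$, then $|F|\ge X/2$ on a ball of radius $cXH^{-m_1'}$. The measure of this ball is at least $c(XH^{-m_1'})^{3d}$. Hence $X=O(H^{-\infty})$. The interpolation inequality
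$$
\|F\|_{C^j}\le C_j\|F\|_{C^0}^{1/2}\|F\|_{C^{2j}}^{1/2}
$$
now shows that $\|F\|_{C^j}=O(H^{-\infty})$ for every $j$, uniformly in $\nu$.

Consequently $\widetilde\omega_0=\sum_HF_{H,0}$ is smooth. The function $\widetilde\omega_\nu=\sum_{H^3\ge h(\nu)}F_{H,\nu}$ is smooth in $(r,w,\theta)$, vanishes for $r\ge1$, and has $C^j$ norm $O(h(\nu)^{-\infty})$. The identity
$$
\omega=\widetilde\omega_0+\sum_{\nu\in\cR}\widetilde\omega_\nu
$$
holds for almost every $n$. The series converges uniformly, so by continuity the identity holds for all $n\notin\cR$.

The function $\omega$ and the sum of all terms other than $\widetilde\omega_\nu$ are continuous at $n=\nu$. Therefore $\widetilde\omega_\nu(0,w,\theta)$ does not depend on $w$. Call this value $a_\nu(\theta)$. The function $\phi(r_\nu)a_\nu(\theta)$ is smooth on $\Ss^{d-1}\times\T^d$, with $C^j$ norm $O(h(\nu)^{-\infty})$. It remains to put
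$$
\omega_0=\widetilde\omega_0+\sum_{\nu\in\cR}\phi(r_\nu)a_\nu,\qquad \Phi_\nu=\frac{\widetilde\omega_\nu-\phi(r)a_\nu}{r},
$$
and to take real parts. Both sides of \eqref{structure} are now continuous, so it holds for every $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
The Gauss map of $\partial D$ is a diffeomorphism and $g$ is smooth. By \eqref{g-star} it is thus enough to prove the corresponding statements for $\omega(\cdot,\theta)$, uniformly in $\theta$. Let $\omega_\nu$ be the term of \eqref{structure} with index $\nu$. By \eqref{structure-bound},
\begin{equation}\label{cone-est}
|\nabla^j_n\omega_\nu|\le C_{j,m}\,h(\nu)^{-m}\,r_\nu^{1-j},\qquad j\ge0 .
\end{equation}
Note also that there are $O(t^d)$ directions of height at most $t$.

(a) Put $\delta_\nu=\frac\kappa2h(\nu)^{-l-1}$, so that $r_\nu\ge2\delta_\nu$ on $\mathcal A_{\kappa,l}$. Define
$$
\omega^\kappa=\omega_0+\sum_{\nu\in\cR}\big(1-\phi(r_\nu/\delta_\nu)\big)\omega_\nu .
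$$
By \eqref{cone-est}, for $j\ge1$ the $C^j$ norm of the term with index $\nu$ is at most $C_{j,m}h(\nu)^{-m}\delta_\nu^{1-j}$. Summing, we get $\|\omega^\kappa\|_{C^j}\le C_j\kappa^{1-j}$. If $\phi(r_\nu(n)/\delta_\nu)\ne0$, then $r_\nu(n)\le\delta_\nu\le\dist(n,\mathcal A_{\kappa,l})$. In that case
$$
|\omega_\nu(n)|\le C_mh(\nu)^{-m}\delta_\nu\le C_mh(\nu)^{-m}\delta_\nu^{1-j}\dist(n,\mathcal A_{\kappa,l})^j .
$$
Summing again gives the required bound on $\omega-\omega^\kappa$.

(b) The first claim follows from (a). Fix any $l$. A direction which is not Diophantine lies within $C|\xi|^{-l-1}$ of $\xi/|\xi|$ for infinitely many $\xi\in\Z^d$. Such directions form a set of dimension at most $d/(l+1)$, and $l$ is arbitrary.

(c) Split $\omega_\nu$ smoothly into pieces supported where $r_\nu\approx2^{-i}$, $i\ge0$. By \eqref{cone-est} for integer $s$, and by interpolation for other $s$, the $i$-th piece has $W^{s,p}$ norm at most
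$$
C_mh(\nu)^{-m}\,2^{-i(1-s+(d-1)/p)} .
$$
This is summable in $i$ and $\nu$.

(d) Take $\Lambda=2\pi\Z^d\cap\nu_0^\perp$. Then $r_\nu(n)\ge|n\cdot\nu_0|/|\nu_0|$ for all $\nu\in\cR$, and we sum \eqref{cone-est}.
\end{proof}

\section{Recovery of the coefficients}\label{sec-inverse}

In this section $N=1$ and $A\in\cS$. Unless stated otherwise, $\Lambda=2\pi\Z^d$.

\subsection{Slowly decaying solutions}\label{sec-bloch}
We recall the link between Bloch waves and correctors (cf. \cite{CV}). The operator $L(0)$ is invertible on periodic functions of mean zero. Hence for small $k\in\C^d$ there is a unique smooth periodic function $\psi(k)$ of mean one such that $L(k)\psi(k)$ is a constant. We denote this constant by $\cE(k)$. Both $\cE$ and $\psi$ are holomorphic in $k$, the latter with values in each $C^j(\T^d)$. By the symmetry of $A$,
$$
\cE(k)=\int_{\T^d}\psi(-k)\,L(k)\psi(k)=\int_{\T^d}\psi(k)\,L(-k)\psi(-k)=\cE(-k).
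$$
Expanding in powers of $k$, we therefore get
\begin{equation}\label{bloch}
\psi(k)=1+ik\cdot\chi-k_\alpha k_\beta\chi_{\alpha\beta}+O(|k|^3),\qquad \cE(k)=A^0k\cdot k+O(|k|^4).
\end{equation}
Here $\chi=(\chi_\alpha)$ are the usual correctors. The functions $\chi_\alpha$ and $\chi_{\alpha\beta}=\chi_{\beta\alpha}$ are real and have mean zero. Comparing powers of $k$ in $L(e^{ik\cdot y}\psi(k))=\cE(k)e^{ik\cdot y}$ shows that the functions
\begin{equation}\label{polys}
y_\alpha+\chi_\alpha,\qquad M_{\alpha\beta}\big(\tfrac12y_\alpha y_\beta+y_\alpha\chi_\beta+\chi_{\alpha\beta}\big)
\end{equation}
solve $Lv=0$ in $\R^d$, provided that $M$ is symmetric and $\tr(A^0M)=0$.

Fix $\xi\in\Lambda^\times$ and $\nu=\xi/|\xi|$. For $w\in\Ss_\nu$, let $p(w)$ be the unique vector of the form
$$
p=-w+z\nu,\qquad \Im z>0,\qquad A^0p\cdot p=0 .
$$

\begin{lem}\label{lem-slow}
Let $n=\nu\cos r+w\sin r$. For small $r>0$ there is $k\in\C^d$ such that
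\begin{equation}\label{orth}
\int_{\T^d}\omega(n,\theta)\,e_\xi(\theta)\,\psi(k,\theta)\,d\theta=0 .
\end{equation}
Moreover $k=|\xi|\sin r\;p_r+O(r^3)$, where $p_r$ depends on $A$ only through $A^0$, and $p_r\to p(w)$ as $r\to0$.
\end{lem}

\begin{proof}
We have $\xi'=|\xi|\sin r\;u$ with $u=\nu\sin r-w\cos r$. We look for $k=|\xi'|(u+zn)$ with $\cE(k)=0$. By \eqref{bloch} this equation reads
$$
A^0(u+zn)\cdot(u+zn)+O(r^2)=0 .
$$
The quadratic on the left has two simple non-real roots. Let $z_r$ be the one in the upper half-plane, and put $p_r=u+z_rn$. The full equation has a root $z=z_r+O(r^2)$, which depends continuously on $(r,w)$.

The function $v=e^{ik\cdot y}\psi(k,y)$ solves $Lv=0$ and decays exponentially as $y\cdot n\to\infty$. On $\partial\Omega_{n,0}$ we have $k\cdot y=\xi'\cdot y=\xi\cdot y$, so there $v=e_\xi\psi(k)$. Hence $\mu(n,e_\xi\psi(k))=0$ for irrational $n$. By continuity the same holds for the other $n$.
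\end{proof}

Inserting \eqref{bloch} into \eqref{orth}, we find that $\mu(\nu,e_\xi)=0$ and
\begin{equation}\label{cone}
\mu(n,e_\xi)=-i|\xi|\,r\;p(w)\cdot\int_{\T^d}\omega(\nu,\theta)e_\xi(\theta)\chi(\theta)\,d\theta+o(r).
\end{equation}
This identifies the leading term at $\nu$ of the expansion in Theorem \ref{thm-structure}.

\begin{proof}[Proof of the assertion in Example \ref{ex-laminate}]
Let $\nu=(1,0,\dots,0)$ and $\Lambda=2\pi\Z\nu$. The function $\omega(\nu,\cdot)$ is real, has mean one, and has frequencies in $\Lambda$. Since $\mu(\nu,e_\xi)=0$ for $\xi=2\pi j\nu$, $j\ge1$, it equals $1$.

Let $a_h$ and $a_m$ be the harmonic and arithmetic means of $a$. Then $A^0=\operatorname{diag}(a_h,a_m,\dots,a_m)$ and $\chi=\chi_1(y_1)\nu$, where $\chi_1'=a_h/a-1\not\equiv0$. Choose $\xi=2\pi j\nu$, $j\ge1$, with $c_{-\xi}(\chi_1)\ne0$. Then \eqref{cone} becomes
$$
\mu(n,e_\xi)=|\xi|\sqrt{a_m/a_h}\;c_{-\xi}(\chi_1)\,r+o(r).
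$$
Take for $g$ a suitable one of $\Re e_\xi$ and $\Im e_\xi$. By Theorem \ref{thm-structure}, near $\nu$ we have $\mu(n,g)=cr+r^2\Psi(r,w)$ with $c\ne0$ and $\Psi$ smooth. The gradient of this function is $c\nabla r+O(r)$, which does not have vanishing mean oscillation at $\nu$. On the other hand, $W^{(d-1)/p,\,p}(\Ss^{d-1})\subset\mathrm{VMO}$ for all $1\le p<\infty$.
\end{proof}

\subsection{A weighted Radon transform}
Let $\sigma(n,\theta)$ be continuous, and smooth in $\theta$ uniformly in $n$. On the space $L^2_0$ of complex periodic functions of mean zero, define $\Op(\sigma)$ by
$$
c_{-\xi}(\Op(\sigma)f)=\int_{\T^d}\sigma(\xi/|\xi|,\theta)\,e_\xi(\theta)f(\theta)\,d\theta,\qquad\xi\in\Lambda^\times .
$$
Expanding $\sigma$ in a Fourier series in $\theta$ writes $\Op(\sigma)$ as a sum of weighted shifts. Hence
\begin{equation}\label{op-norm}
\|\Op(\sigma)\|\le\sum_{\eta\in\Lambda}\sup_n|c_\eta(\sigma(n,\cdot))| .
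\end{equation}
Formula \eqref{cone} leads us to the operator $P_A=\Op(\omega)$. It records the Fourier coefficients of the integrals of $f$ over the closed hyperplanes of the torus, taken with weight $\omega$. For constant $A$ we have $\omega=1$ and $P_A=I$, which is the case of the ordinary Radon transform on the torus (cf. \cite{Il}).

\begin{lem}\label{lem-fredholm}
The weight $\omega$ is strictly positive, and $P_A$ is a Fredholm operator.
\end{lem}

\begin{proof}
Let $n$ be irrational, let $\varphi\ge0$ be smooth and periodic, and let $v$ solve \eqref{bl} with $a=0$. By the maximum principle $v\ge0$. Hence $\omega\ge0$. For $1\le t\le1+2\sqrt d$ consider the periodic function
$$
\varphi_t(y)=\int_{\{z\perp n,\ |z|\le\sqrt d\}}\varphi(y-tn+z)\,d\sigma(z).
$$
For a point $y$ with $y\cdot n=t$, take a smooth bounded subdomain of $\Omega_{n,0}$, of fixed shape, which contains $y$ and has the disc of integration in its boundary. By the Harnack inequality and Hopf's lemma, its Poisson kernel with pole at $y$ is bounded below. Therefore $v\ge c\varphi_t$ on $\partial\Omega_{n,t}$, with $c>0$ independent of $n$ and $t$.

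The comparison principle in $\Omega_{n,t}$ and part 2 of Theorem \ref{thm-known} give $\mu(n,\varphi)\ge c\,\mu(n,\varphi_t)$. We integrate this in $t$. The cylinder swept out by the discs contains a unit cube, so $\int\varphi_t\,dt\ge\int_{\T^d}\varphi$ at every point. Thus $\mu(n,\varphi)\ge c'\int_{\T^d}\varphi$, which means that $\omega\ge c'$. By continuity this holds for all $n$.

Next, the difference $\Op(\sigma_1)\Op(\sigma_2)-\Op(\sigma_1\sigma_2)$ is always compact. By \eqref{op-norm} it suffices to check this for $\sigma_i=a_i(n)e_{\eta_i}(\theta)$. In that case, up to an operator of finite rank, the difference is a shift with weights
$$
a_1\Big(\frac\xi{|\xi|}\Big)\Big[a_2\Big(\frac{\xi+\eta_1}{|\xi+\eta_1|}\Big)-a_2\Big(\frac\xi{|\xi|}\Big)\Big],
$$
and these tend to zero as $|\xi|\to\infty$. Hence $\Op(1/\omega)$ inverts $P_A$ modulo compact operators.
\end{proof}

\begin{lem}\label{lem-holo}
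The map $A\mapsto P_A$ is continuous from $\cS$ to the bounded operators on $L^2_0$. For $A,B\in\cS$, the map $t\mapsto P_{(1-t)A+tB}$ extends holomorphically to a neighbourhood of $[0,1]$.
\end{lem}

\begin{proof}
Let $A_z=A+zA'$, where $A'$ is smooth, periodic, real and symmetric. Let $z$ range over a bounded connected open set $U\subset\C$ which meets $\R$, and on which $\Re(A_zF\cdot\overline F)\ge\lambda|F|^2$ for all $F\in\C^d$, for some $\lambda>0$. The proofs of Lemmas \ref{lem-resolvent} and \ref{lem-galerkin} use only this inequality and bounds on the derivatives of the coefficients, finitely many for each $m$. So the numbers $\mu^H_\xi(n)$ associated with $A_z$ are holomorphic in $U$ and bounded by $C\la\xi\ra^{-d-1}$. Here $C$ depends only on $\lambda$ and $\sup_U\|A_z\|_{C^j}$, for some fixed $j$.

If $\Theta(n)<\infty$, these numbers converge for real $z$ as $H\to\infty$, by Lemma \ref{lem-approx}. By Vitali's theorem, the tail $\mu(n,e_\xi)$ of $A_z$ extends holomorphically to $U$, with the same bound. A second application of Vitali's theorem, together with continuity in $n$ for real $z$, gives this for every $n$. By \eqref{op-norm}, $P_{A_z}$ extends to a bounded operator function on $U$ with holomorphic matrix entries. Such a function is holomorphic in norm.

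The choice $A'=B-A$ proves the second claim. For the first, take $A'=(B-A)/\|B-A\|_{C^j}$, and let $U$ be a small disc around $0$ which depends only on $A$. Cauchy's estimate gives $\|P_B-P_A\|\le C\|B-A\|_{C^j}$ when the right-hand side is small.
\end{proof}

\subsection{Uniqueness}
The pairs $(\nabla v(y),\nabla^2v(y))$ lie in a real vector space of dimension $J=d+d(d+1)/2$. Fix a basis of the symmetric matrices of trace zero. For each element $M'$ of this basis, use
$$
M=M'-\frac{\tr(A^0M')}{\tr A^0}\,I
$$
in \eqref{polys}. Together with the $d$ functions $y_\alpha+\chi_\alpha$, this gives $J-1$ solutions $v_1,\dots,v_{J-1}$. Let $\Delta_A(y)$ be the Gram determinant of the vectors $(\nabla v_i(y),\nabla^2v_i(y))$. We define $\cG$ as the set of $A\in\cS$ such that
\begin{itemize}
\item[(G1)] $P_A$ is invertible;
\item[(G2)] $\Delta_A$ does not vanish to infinite order at any point of $[0,1]^d$.
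\end{itemize}
The use of analytic Fredholm theory to obtain generic uniqueness follows \cite{SU}. The recovery of an operator from the second order jets of its solutions is as in \cite{BU}.

\begin{proof}[Proof of Theorem \ref{thm-inverse}]
\emph{Step 1: $\cG$ is open and dense.} For constant $A$ we have $P_A=I$ and $\Delta_A>0$, so $A\in\cG$. Condition (G1) is open by Lemma \ref{lem-holo}. Condition (G2) is open because $[0,1]^d$ is compact and $\Delta_A\in C^\infty([0,1]^d)$ depends continuously on $A$.

Trigonometric polynomials are dense in $\cS$. Let $A_1\in\cS$ be one, and put $A_t=(1-t)I+tA_1$. By Lemmas \ref{lem-fredholm} and \ref{lem-holo}, $P_{A_t}$ is a holomorphic family of Fredholm operators in a connected neighbourhood of $[0,1]$. It is invertible at $t=0$. By the analytic Fredholm theorem \cite[Chapter XI]{GGK}, it is invertible outside a discrete set. Thus (G1) holds for all but finitely many $t\in[0,1]$.

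The number $\Delta_{A_t}(0)$ is real analytic in $t$ and non-zero at $t=0$. So it too is non-zero for all but finitely many $t\in[0,1]$. Since $A_t$ is real analytic in $y$, so is $\Delta_{A_t}$, and (G2) holds for these $t$. Hence $A_1$ lies in the closure of $\cG$.

\smallskip
\emph{Step 2: the homogenized matrix and the weight.} Let $A\in\cG$ and $B\in\cS$ have the same limits. If $g$ does not depend on $y$, then $g^*=g$. So every quadratic polynomial annihilated by $\nabla\cdot A^0\nabla$ is also annihilated by $\nabla\cdot B^0\nabla$. It follows that $B^0=cA^0$ with $c>0$. After dividing $B$ by $c$ we may assume $B^0=A^0$.

Now take $g=g(y)$. The function $u_0$ attains the continuous boundary values $\mu(n(x),g)$, and the Gauss map is onto. Hence $A$ and $B$ have the same weight $\omega$.

\smallskip
\emph{Step 3: the correctors.} Fix $\xi\in\Lambda^\times$, $\nu=\xi/|\xi|$ and $w\in\Ss_\nu$. Apply Lemma \ref{lem-slow} to $A$ and to $B$. The two vectors $k^A$ and $k^B$ differ by $O(r^3)$. Subtracting the two identities \eqref{orth}, we get
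\begin{equation}\label{diff}
\int_{\T^d}\omega(n,\theta)\,e_\xi\,\big(\psi^A(k^A)-\psi^B(k^A)\big)\,d\theta=O(r^3).
\end{equation}

We need two facts about the vectors $p(w)$. Up to positive factors, they are exactly the vectors $\widetilde w+i\nu$, where $\widetilde w$ is real and satisfies
$$
A^0\widetilde w\cdot\nu=0,\qquad A^0\widetilde w\cdot\widetilde w=A^0\nu\cdot\nu .
$$
Using both $\widetilde w$ and $-\widetilde w$, we see first that the $p(w)$ span $\C^d$. Second, the span of the matrices $p(w)\otimes p(w)$ contains all $\widetilde w\otimes\widetilde w-\nu\otimes\nu$ and all $\widetilde w\otimes\nu+\nu\otimes\widetilde w$. Passing to an $A^0$-orthonormal basis shows that this span is the space of all symmetric $M$ with $\tr(A^0M)=0$.

Divide \eqref{diff} by $r$ and let $r\to0$. By \eqref{bloch} and the first fact,
$$
\int_{\T^d}\omega(\nu,\theta)\,e_\xi\,(\chi^A_\alpha-\chi^B_\alpha)\,d\theta=0\qquad\text{for each }\alpha .
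$$
As $\xi$ is arbitrary, $P_A(\chi_\alpha^A-\chi_\alpha^B)=0$. By (G1), $\chi^A=\chi^B$. The terms of first order in \eqref{diff} now cancel exactly, and we divide by $r^2$ instead. By the second fact,
$$
P_A\big(M_{\alpha\beta}(\chi^A_{\alpha\beta}-\chi^B_{\alpha\beta})\big)=0\qquad\text{whenever }\tr(A^0M)=0 .
$$
Using (G1) again, we conclude that the solutions $v_1,\dots,v_{J-1}$ are the same for $A$ and $B$.

\smallskip
\emph{Step 4: the coefficients.} At each point $y$, the two linear forms
$$
(F,X)\mapsto\Div A(y)\cdot F+\tr(A(y)X),\qquad (F,X)\mapsto\Div B(y)\cdot F+\tr(B(y)X)
$$
vanish on the vectors $(\nabla v_i(y),\nabla^2v_i(y))$. Where $\Delta_A(y)\ne0$ these vectors span a hyperplane, so the two forms are proportional. By (G2) this happens on a dense subset of $[0,1]^d$. By continuity and periodicity, we have everywhere
$$
B=\beta A,\qquad \Div B=\beta\Div A,
$$
where $\beta=\tr B/\tr A$ is a smooth scalar function. The first equation gives $\Div B=\beta\Div A+A\nabla\beta$. Hence $\nabla\beta=0$, and the theorem is proved.
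\end{proof}

\subsection{Concluding remarks}
The proof of Theorem \ref{thm-inverse} is constructive. The operator $P_A$ is built from $\omega$, so condition (G1) can be tested on the homogenized data. By \eqref{cone}, the first order behaviour of the tails at the rational directions gives $P_A\chi$, and hence $\chi$. The second order behaviour gives the remaining solutions in \eqref{polys}.

The proof of Theorem \ref{thm-structure} also shows that $\omega^H\to\omega$ uniformly in $n$, faster than any power of $H$, along the dyadic sequence. Thus the finite system \eqref{def-omegaH} computes the tail with an accuracy that does not depend on the arithmetic of the normal.

Several questions remain open. We have not proved that $\cG$ can be replaced by $\cS$ in Theorem \ref{thm-inverse}. Radon transforms with a general positive weight may fail to be injective \cite{Bo}, so further properties of $\omega$ would be needed. We have not treated the inverse problem for non-symmetric equations or for systems. We also do not know whether $g^*$ can be smooth for all $g$ when the adjoint correctors do not vanish.

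\appendix
\section{Two auxiliary lemmas}

\subsection{Matrices concentrated near the diagonal}
The following fact is well known (cf. \cite{Ja}). We include the proof because we need uniform constants.

\begin{lem}\label{lem-jaffard}
Let $E\subset2\pi\Z^d$, and let $\cM=(\cM_{\xi\eta})_{\xi,\eta\in E}$ be a matrix with $N\times N$ blocks. Suppose that $|\cM_{\xi\eta}|\le K_m\la\xi-\eta\ra^{-m}$ for all $m$, and that $\Re\la\cM f,f\ra\ge c\|f\|^2$ with $c>0$. Then
$$
|(\cM^{-1})_{\xi\eta}|\le K_m'\la\xi-\eta\ra^{-m},
$$
where $K'_m$ depends only on $m$, $d$, $N$, $c$ and $K_{m+d+1}$.
\end{lem}

\begin{proof}
For $z\in\R^d$, the matrix $\cM(z)$ with blocks $e^{iz\cdot(\xi-\eta)}\cM_{\xi\eta}$ is unitarily equivalent to $\cM$. So $\|\cM(z)^{-1}\|\le1/c$. By Schur's test, $\cM(z)$ is smooth in operator norm, and its derivatives of order at most $m$ are bounded by $CK_{m+d+1}$. Hence the derivatives of $\cM(z)^{-1}$ up to order $m$ are bounded in norm. Since the blocks of $\cM(z)^{-1}$ are $e^{iz\cdot(\xi-\eta)}(\cM^{-1})_{\xi\eta}$, the claim follows.
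\end{proof}

\subsection{Integrals along lines passing near a singular point}
The next lemma is an elementary case of the push-forward of conormal functions \cite{Me}. Such integrals usually contain logarithms. These are absent here because the hypothesis is imposed for both signs of $s$.

\begin{lem}\label{lem-line}
Let $q\in\{0,1,2\}$, and let $F$ be a function on $\R^2\setminus\{0\}$ such that
$$
F(s\vartheta)=s^{-q}\Phi(s,\vartheta)\qquad\text{for all } s\in\R\setminus\{0\},\ \vartheta\in\Ss^1,
$$
where $\Phi\in C^\infty(\R\times\Ss^1)$ is supported in $|s|\le2$. Then
$$
x^{\max\{q-1,0\}}\int_\R F(x,\sigma)\,d\sigma,\qquad0<x\le1,
$$
extends smoothly to $[0,1]$, and each of its derivatives is bounded in terms of finitely many derivatives of $\Phi$. If $\Phi$ depends smoothly on parameters, the same holds jointly in $x$ and the parameters.
\end{lem}

\begin{proof}
If $q=2$, then $xF=s^{-1}\vartheta_1\Phi$. If $q=0$, then $F=s^{-1}(s\Phi)$. So we may assume $q=1$. Split the integral using the cut-off $\phi(\sigma/2x)$. The substitution $\sigma=xv$ turns the inner part into
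$$
\int_\R\phi(v/2)\,\la v\ra^{-1}\,\Phi\Big(x\la v\ra,\frac{(1,v)}{\la v\ra}\Big)\,dv,
$$
which is smooth in $x$. In the outer part put $v=x/\sigma$, $s=\sigma\la v\ra$ and $\vartheta=(v,1)/\la v\ra$. This part takes the form
$$
\mathcal J[\Psi](x)=\int_\R\Psi\Big(\sigma,\frac x\sigma\Big)\frac{d\sigma}\sigma=\int_\R\Psi\Big(\frac xv,v\Big)\frac{dv}v ,
$$
where $\Psi(\sigma,v)=(1-\phi(1/2v))\la v\ra^{-1}\Phi(s,\vartheta)$ is smooth and supported in $[-2,2]^2$.

Now let $\Psi$ be any smooth function supported in this square. Pairing $\sigma$ with $-\sigma$, we get
\begin{equation}\label{J-bound}
|\mathcal J[\Psi](x)|\le C\|\Psi\|_{C^1}\int_{x/2}^2\Big(\sigma+\frac x\sigma\Big)\frac{d\sigma}\sigma\le C\|\Psi\|_{C^1}.
\end{equation}
Differentiating the two expressions for $\mathcal J$ gives
$$
x\,\mathcal J[\Psi]'=\mathcal J[v\partial_v\Psi]=\mathcal J[\sigma\partial_\sigma\Psi].
$$
Differentiating the last term once more, we obtain $(x\,\mathcal J[\Psi]')'=\mathcal J[\partial_\sigma\partial_v\Psi]$. Moreover, as $x\to0$,
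$$
\mathcal J[v\partial_v\Psi](x)=\int_\R(\partial_v\Psi)(x/v,v)\,dv\longrightarrow\int_\R(\partial_v\Psi)(0,v)\,dv=0 .
$$
Therefore
$$
\mathcal J[\Psi]'(x)=\int_0^1\mathcal J[\partial_\sigma\partial_v\Psi](tx)\,dt .
$$
By induction and \eqref{J-bound}, the $j$-th derivative of $\mathcal J[\Psi]$ is bounded on $(0,1]$ by $C\|\Psi\|_{C^{2j+1}}$. Derivatives in the parameters commute with $\mathcal J$, so the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} H. Aleksanyan, \emph{Regularity of boundary data in periodic homogenization of elliptic systems in layered media}, Manuscripta Math. 154 (2017).

\bibitem{ASS} H. Aleksanyan, H. Shahgholian, P. Sj\"olin, \emph{Applications of Fourier analysis in homogenization of the Dirichlet problem: $L^p$ estimates}, Arch. Ration. Mech. Anal. 215 (2015).

\bibitem{AKMP} S. Armstrong, T. Kuusi, J.-C. Mourrat, C. Prange, \emph{Quantitative analysis of boundary layers in periodic homogenization}, Arch. Ration. Mech. Anal. 226 (2017).

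\bibitem{BU} G. Bal, G. Uhlmann, \emph{Reconstruction of coefficients in scalar second-order elliptic equations from knowledge of their solutions}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{Bo} J. Boman, \emph{An example of non-uniqueness for a generalized Radon transform}, J. Anal. Math. 61 (1993).

\bibitem{CK} S. Choi, I. Kim, \emph{Homogenization for nonlinear PDEs in general domains with oscillatory Neumann boundary data}, J. Math. Pures Appl. 102 (2014).

\bibitem{CV} C. Conca, M. Vanninathan, \emph{Homogenization of periodic structures via Bloch decomposition}, SIAM J. Appl. Math. 57 (1997).

\bibitem{FK} W. M. Feldman, I. Kim, \emph{Continuity and discontinuity of the boundary layer tail}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{FZ} W. M. Feldman, Y. P. Zhang, \emph{Continuity properties for divergence form boundary data homogenization problems}, Anal. PDE 12 (2019).

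\bibitem{GM} D. G\'erard-Varet, N. Masmoudi, \emph{Homogenization and boundary layers}, Acta Math. 209 (2012).

\bibitem{GGK} I. Gohberg, S. Goldberg, M. A. Kaashoek, \emph{Classes of Linear Operators, Vol. I}, Birkh\"auser, 1990.

\bibitem{Il} J. Ilmavirta, \emph{On Radon transforms on tori}, J. Fourier Anal. Appl. 21 (2015).

\bibitem{Ja} S. Jaffard, \emph{Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

\bibitem{LTY} S. Luo, H. V. Tran, Y. Yu, \emph{Some inverse problems in periodic homogenization of Hamilton--Jacobi equations}, Arch. Ration. Mech. Anal. 221 (2016).

\bibitem{Me} R. B. Melrose, \emph{Calculus of conormal distributions on manifolds with corners}, Int. Math. Res. Not. (1992).

\bibitem{Mo} S. Moskow, \emph{A cell problem for the boundary density and approximation of boundary correctors in homogenization theory}, arXiv:2610.17026.

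\bibitem{Po} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982).

\bibitem{Pr} C. Prange, \emph{Asymptotic analysis of boundary layer correctors in periodic homogenization}, SIAM J. Math. Anal. 45 (2013).

\bibitem{SZ1} Z. Shen, J. Zhuge, \emph{Boundary layers in periodic homogenization of Neumann problems}, Comm. Pure Appl. Math. 71 (2018).

\bibitem{SZ2} Z. Shen, J. Zhuge, \emph{Regularity of homogenized boundary data in periodic homogenization of elliptic systems}, J. Eur. Math. Soc. 22 (2020).

\bibitem{SU} Z. Sun, G. Uhlmann, \emph{Generic uniqueness for an inverse boundary value problem}, Duke Math. J. 62 (1991).

\end{thebibliography}

\end{document}
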